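\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,dsfont,geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathds 1}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\uTr}{\underline{\operatorname{Tr}}\,}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
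\numberwithin{section}{part}

\title[Unstable Fermi surfaces in Hartree--Fock crystals]{Unstable Fermi surfaces in Hartree--Fock crystals: loss of periodicity in the thermodynamic limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Catto, Le Bris \& Lions introduced a periodic Hartree--Fock energy as the candidate for the thermodynamic limit of a crystal, and left open whether it is that limit. We prove that in general it is not. For every lattice, every periodic arrangement of point nuclei and every number of spin states, the energy per cell of large crystals stays strictly below the periodic minimum once the lattice spacing is small enough. At any spacing, the same holds if a periodic minimiser is a metal with even band functions, for instance a time-reversal invariant metal. This extends Overhauser's instability from the homogeneous electron gas to crystals, where the Fermi surface is unknown and has no \emph{a priori} regularity. We treat this surface as an unstable free boundary. Adapting an idea of Ferreri, Mazari-Fouquer \& Prunier, we obtain its non-degeneracy from a second-order optimality condition in a negative Sobolev norm.
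\end{abstract}

\maketitle

\textbf{Keywords:} Hartree--Fock theory, thermodynamic limit, symmetry breaking, Fermi surface, unstable free boundary problems.

\textbf{AMS-Subject Classification:} 35Q40, 35R35, 81V70, 82D35.

\tableofcontents

\part{Introduction}

\section{Main results}

\subsection{Aim of the paper and informal statement of the results}
Place nuclei periodically in a large region of $\R^3$, add enough electrons to make the system neutral, and minimise the Hartree--Fock energy. Band-structure computations replace this problem by a simpler one, in which the electrons are \emph{assumed} to have the period of the nuclei. Catto, Le Bris \& Lions \cite{CLL} gave this periodic problem a rigorous formulation and raised the following question:
\begin{quote}
Does the Hartree--Fock energy per cell of a large crystal converge to the minimum of the periodic Hartree--Fock energy?
\end{quote}
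They answered positively for the convex model obtained by dropping the exchange term. For the full model the question has, to our knowledge, remained open. We prove the following.
\begin{enumerate}
\item \underline{Dense crystals:} the answer is negative for every crystal whose lattice spacing is small enough (Theorem \ref{Th:Dense}).
\item \underline{Metals:} at any spacing, the answer is negative if a periodic minimiser is metallic and has even band functions (Theorem \ref{Th:Metal}).
\end{enumerate}
In both cases a state with a longer period has strictly lower energy.

\subsection{Mathematical setting and main results}

\subsubsection{Finite crystals}
We fix a lattice $\cL\subset\R^3$ of covolume one, a number $q\geq1$ of spin states, and a finite family of nuclei
\[
\fn=\sum_i z_i\delta_{y_i},\qquad z_i>0,\qquad Z:=\sum_i z_i\in\mathbb N,
\]
the $y_i$ being distinct modulo $\cL$. The physical crystal is this configuration dilated by a factor $\lambda>0$, the \emph{lattice spacing}. After a change of units, $\lambda$ multiplies the Coulomb terms. For a finite set $\Lambda\subset\cL$, let $\fn_\Lambda:=\sum_{R\in\Lambda}\fn(\cdot-R)$ and
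\[
E(\Lambda):=\inf_\Gamma\left\{\Tr(-\Delta\Gamma)+\frac\lambda2D(\rho_\Gamma-\fn_\Lambda,\rho_\Gamma-\fn_\Lambda)-\frac\lambda2\iint\frac{|\Gamma(x,y)|^2}{|x-y|}\,dx\,dy\right\}.
\]
Here $\Gamma$ ranges over the operators on $L^2(\R^3;\C^q)$ with $0\leq\Gamma\leq1$, $\Tr\Gamma=Z\,\#\Lambda$ and finite kinetic energy. Its density is $\rho_\Gamma(x)=\tr_{\C^q}\Gamma(x,x)$, and
\[
D(f,g):=\iint_{\{x\neq y\}}\frac{df(x)\,dg(y)}{|x-y|},
\]
so that the self-energy of the nuclei is omitted. Restricting $\Gamma$ to projections does not change $E(\Lambda)$, by Lieb's principle \cite{Lieb}. We call $\{\Lambda_n\}_n$ a \emph{van Hove sequence} if $\#(\Lambda_n\triangle(\Lambda_n+R))/\#\Lambda_n\to0$ for every $R\in\cL$.

\subsubsection{The periodic problem}
Let $\cL^*:=\{G:\,G\cdot\cL\subset2\pi\mathbb Z\}$, and let $\cG(x):=4\pi\sum_{G\in\cL^*\setminus\{0\}}|G|^{-2}e^{iG\cdot x}$ be the periodic Coulomb potential. For an operator $Q$ commuting with the translations of $N\cL$, $N\geq1$, we set
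\[
\uTr Q:=\fint\rho_Q,\qquad
\cD(Q):=4\pi\!\!\sum_{G\in N^{-1}\cL^*\setminus\{0\}}\!\!\frac{|\widehat{\rho_Q}(G)|^2}{|G|^2},\qquad
\cX(Q):=\fint\int_{\R^3}\frac{|Q(x,y)|^2}{|x-y|}\,dy\,dx,
\]
where $\fint$ is the mean over a period and $\widehat\rho(G)=\fint\rho\, e^{-iG\cdot x}$. Let $\cK_N$ be the set of $N\cL$-periodic operators $\gamma$ such that $0\leq\gamma\leq1$, $\uTr\gamma=Z$ and $T(\gamma):=\uTr(-\Delta\gamma)<\infty$. The energy per cell is
\[
\cE(\gamma):=T(\gamma)+\lambda\left(-\fint(\cG*\fn)\rho_\gamma+\frac12\cD(\gamma)-\frac12\cX(\gamma)+c_M\right),
\]
with the Madelung constant $c_M:=\frac12\lim_{x\to0}\big(\sum_{i,i'}z_iz_{i'}\cG(x+y_i-y_{i'})-\sum_iz_i^2/|x|\big)$. We write
\[
I_N:=\inf_{\cK_N}\cE\leq I_1.
\]
The periodic problem of \cite{CLL} is $I_1$, and the question above is whether
\begin{equation}\label{Eq:TL}\tag{TL}
\lim_{n\to\infty}\frac{E(\Lambda_n)}{\#\Lambda_n}=I_1.
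\end{equation}

We need two background facts. They are in the spirit of \cite{CLL}, and we prove them for our class of crystals in Appendix \ref{Ap:Background}.

\begin{proposition}\label{Pr:Background}
The following hold.
\begin{enumerate}
\item $I_1$ is attained, and the minimisers satisfy $T(\gamma)\leq C$ uniformly in $\lambda\in(0;1]$.
\item For every $N\geq 1$ and every van Hove sequence, $\limsup_n E(\Lambda_n)/\#\Lambda_n\leq I_N$.
\end{enumerate}
\end{proposition}

Our first result needs no assumption on the minimisers.

\begin{theorem}[Dense crystals]\label{Th:Dense}
For every $\cL$, $\fn$ and $q$ there exists $\lambda_0>0$ with the following property. For any $\lambda\in(0;\lambda_0)$ there is an $N$ such that, along every van Hove sequence,
\begin{equation}\label{Eq:Strict}
\limsup_{n\to\infty}\frac{E(\Lambda_n)}{\#\Lambda_n}\leq I_N<I_1.
\end{equation}
In particular, \eqref{Eq:TL} fails.
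\end{theorem}

\subsubsection{Bands and metals}
Let $\fh:=L^2(\R^3/\cL;\C^q)$ and let $\cB$ be a bounded fundamental domain of $\cL^*$, so that $|\cB|=(2\pi)^3$. An $\cL$-periodic operator $B$ has Bloch fibres $B_k$, $k\in\R^3$, which act on $\fh$ and satisfy
\[
B(x,y)=\fint_{\cB}e^{ik\cdot(x-y)}B_k(x,y)\,dk,\qquad B_{k+G}=e^{-iG\cdot x}B_ke^{iG\cdot x}\quad(G\in\cL^*).
\]
We denote by $X_B$ the operator with kernel $B(x,y)/|x-y|$. The mean-field operator of a minimiser $\gamma$ for $I_1$ is
\[
H:=-\Delta+\lambda V-\lambda X_\gamma,\qquad V:=\int_{\R^3/\cL}\cG(\cdot-y)\rho_\gamma(y)\,dy-\cG*\fn.
\]
The eigenvalues $\e_1(k)\leq\e_2(k)\leq\dots$ of $H_k$ are the \emph{bands}. They are continuous and $\cL^*$-periodic, and we set $\e_0:=-\infty$. Since $\cE$ is quadratic,
\begin{equation}\label{Eq:Expansion}
\cE(\gamma+Q)-\cE(\gamma)=\uTr(HQ)+\frac\lambda2\big(\cD(Q)-\cX(Q)\big)\qquad\text{whenever }\gamma+Q\in\cK_N.
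\end{equation}
As $\cK_1$ is convex, $\gamma$ minimises $\uTr(H\,\cdot)$ on $\cK_1$. By the bathtub principle there is a \emph{Fermi level} $\mu\in\R$ such that
\begin{equation}\label{Eq:Aufbau}
\one(H_k<\mu)\leq\gamma_k\leq\one(H_k\leq\mu)\qquad\text{for a.e. }k.
\end{equation}

\begin{definition}
A minimiser for $I_1$ is \emph{metallic} if $\min\e_j<\mu<\max\e_j$ for some $j$. It has \emph{even bands} if $\e_j(-k)=\e_j(k)$ for all $j$ and $k$.
\end{definition}

The bands are even if $\gamma$ is invariant under time reversal, or if $\gamma$ and the nuclei share a centre of inversion.

\begin{theorem}[Metals]\label{Th:Metal}
Let $\lambda>0$ be arbitrary. If some minimiser for $I_1$ is metallic and has even bands, then \eqref{Eq:Strict} holds for some $N$.
\end{theorem}

\begin{remark}[Other periods]
Nothing is assumed about the shape of the Fermi surface or about band crossings. Nor does $\cL$ have to be the smallest period of the nuclei, so the theorem applies to every $N\cL$ after rescaling. Hence a state of any period that attains $\inf_NI_N$ is never a metal with even bands.
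\end{remark}

\subsection{From Hartree--Fock crystals to unstable free boundary problems}
Ferreri, Mazari-Fouquer \& Prunier \cite{FMP} maximise a functional of a control $0\leq m\leq1$. The first variation at an optimiser $m^*$ is given by a switching function $\eta$. The second variation is coercive in $W^{-1,2}$ up to lower-order terms, and those terms are absorbed when the perturbation has small support. This gives
\begin{equation}\label{Eq:FMP}
\alpha\|m-m^*\|_{W^{-1,2}}^2\leq\int\eta\,(m^*-m).
\end{equation}
From \eqref{Eq:FMP} they deduce that $m^*$ is a characteristic function, and they obtain non-degeneracy of the blow-ups of $\eta$ without any sign condition on $\Delta\eta$. A logarithmic divergence in the second variation then excludes singular points in the plane, as in \cite{MW,CKT}.

Our problem has this structure in momentum space. The control is $k\mapsto\gamma_k$, the switching function is $\mu-H_k$, and the free boundary is the Fermi surface. The singular part of the exchange operator is $|k|^{-2}*\gamma_k$, so the relevant energy is
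\[
\cR(\phi):=\iint_{\R^3\times\R^3}\frac{\phi(k)\phi(k')}{|k-k'|^2}\,dk\,dk',
\]
which is a positive multiple of $\|\phi\|^2_{\dot H^{-1/2}(\R^3)}$.

There are two differences. First, the control is operator-valued, and several bands may meet at the Fermi level. Second, the logarithmic divergence now occurs at \emph{regular} points, as soon as two of them have opposite normals. It therefore excludes the free boundary altogether.

\subsection{Main ideas of the proof}
We assume that $I_N=I_1$ for all $N$ and look for a contradiction.
\begin{itemize}
\item We prove an analogue of \eqref{Eq:FMP}, as well as a stability inequality for perturbations that couple an occupied state at $k$ with an empty state at $k+\kappa$.
\item We study \emph{exposed points}, where the Fermi surface is touched by a ball of empty states. The analogue of \eqref{Eq:FMP} forces the slope of the band to diverge there. This starts an improvement of flatness, which confines the surface to a slab of width $r^{1+\beta}$ at scale $r$.
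\item Given two exposed points with opposite normals, a test function of Overhauser type costs $r^2|\log r|^2$ and gains $r^2|\log r|^3$. This violates stability.
\item Such a pair exists for small $\lambda$ because the bands are close to the free ones. For even bands one exposed point is enough. If there were none, an occupied band and an empty band would touch along a whole surface, which also violates stability.
\end{itemize}

\subsection{Plan of the article}
Part \ref{Pa:OC} contains the optimality conditions and Part \ref{Pa:BU} the analysis at exposed points. Theorems \ref{Th:Dense} and \ref{Th:Metal} are proved in Part \ref{Pa:Instability}.

\subsection{Notational conventions}
\begin{itemize}
\item Unless stated otherwise, the constants $c,C>0$ and those hidden in $\lesssim$ and $O(\cdot)$ may depend on the crystal, on $\lambda$ and $\gamma$, and on the bands and base points under consideration.
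\item $\B(k;r)$ is an open ball, and $\omega(t):=t\log(1/t)$ for $0<t\leq\frac14$.
\item Once a unit vector $e$ is fixed, we write $p=p'+te$ with $p'\cdot e=0$.
\item Eigenvectors are normalised and chosen measurably in $k$. Statements about $\gamma_k$ hold for a.e. $k$.
\end{itemize}

\section{References, comments and open problems}

\subsection{Earlier work}

\subsubsection{Thermodynamic limits of crystals}
The analogue of \eqref{Eq:TL} is known for the Thomas--Fermi model \cite{LS}, the Thomas--Fermi--von Weizs\"acker model \cite{CLL98} and the reduced Hartree--Fock model \cite{CLL}; see the survey \cite{LBL}. All three are convex. For the periodic Hartree--Fock model, existence of minimisers is due to \cite{CLL}. Ghimenti \& Lewin \cite{GL} showed that minimisers are projections and that the Fermi level is either empty or completely filled. Like \cite{Lieb,BLLS} for molecules, they use the concavity of the exchange term. The first two points of Theorem \ref{Th:OC} are a quantitative form of their argument. They show that for a metal the Fermi level is not an eigenvalue of $H$.

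\subsubsection{The homogeneous electron gas}
The closest earlier result is Overhauser's \cite{O62,O68}: in a uniform background, the Fermi ball is unstable under the formation of density waves. The coupling of two opposite patches of the Fermi surface in Section \ref{Se:Overhauser} is his idea. Estimates of the energy gain are given in \cite{DBBH}, and Gontier, Hainzl \& Lewin \cite{GHL} proved that it is exponentially small at high density. These works start from an explicit sphere and an explicit dispersion relation. Theorem \ref{Th:Dense} does not follow from them by comparing energies, since point nuclei change the energy by far more than this gain. The divergence of the Hartree--Fock Fermi velocity goes back to Bardeen \cite{Bardeen}, and was discussed for crystals by Monkhorst \cite{Monkhorst}.

\subsubsection{Symmetry breaking in other periodic models}
Loss of periodicity has been proved when the exchange term is replaced with a local one carrying a large coefficient \cite{Ricaud,GLN}, and in the Hartree--Fock theory of the half-filled Hubbard model \cite{BLS}. Here the exchange term is the true one.

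\subsubsection{Unstable free boundaries}
Besides \cite{FMP,MW,CKT}, we use an idea of Andersson, Shahgholian \& Weiss \cite{ASW}, who follow a logarithmically growing Taylor coefficient from one scale to the next. Scalar unstable problems of fractional order are studied in \cite{ASVG}. For recent related work on vortex patches, see \cite{CWW}.

\subsection{Further comments}
We do not compute $\lambda_0$. In particular, Theorem \ref{Th:Dense} does not decide the particular value $\lambda=1$ to which the spacing is normalised in \cite{CLL}; there only Theorem \ref{Th:Metal} applies. We do not identify the true limit either, and it is natural to ask whether it equals $\inf_NI_N$. Our arguments say nothing about insulators. Finally, evenness is only used to produce a second exposed point, and we do not know whether Theorem \ref{Th:Metal} holds without it.

\part{From Hartree--Fock crystals to free boundary problems}\label{Pa:OC}

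\section*{Plan of the part}
Section \ref{Se:MeanField} isolates the singular part of the mean-field operator. Section \ref{Se:OC} derives the second-order optimality conditions. Throughout, $\gamma$ is a minimiser for $I_1$.

\section{The mean-field operator}\label{Se:MeanField}

\subsection{Main result}

\begin{proposition}\label{Pr:MeanField}
The following hold.
\begin{enumerate}
\item \underline{Singular part of the exchange:} for each $k_0$, the map
\[
p\mapsto(X_\gamma)_{k_0+p}-\frac1{2\pi^2}\int_{\{|y|<1\}}\frac{\gamma_{k_0+y}}{|p-y|^2}\,dy
\]
is smooth on $\B(0;\frac12)$ for the operator norm. Moreover, $\|(X_\gamma)_{k+p}-(X_\gamma)_k\|\lesssim\omega(|p|)$ for $|p|\leq\frac14$.
\item \underline{Regularity of the bands:} for each $j$,
\begin{equation}\label{Eq:LogLip}
|\e_j(k+p)-\e_j(k)|\lesssim\omega(|p|)\qquad\text{for }|p|\leq\tfrac14.
\end{equation}
For $k$ in a bounded set, the associated eigenvectors are bounded in $H^2$. They are thus bounded in $L^\infty$ and lie in a compact subset of $\fh$.
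\end{enumerate}
\end{proposition}

\subsection{The exchange operator in momentum space}
The proof relies on the following lemma.

\begin{lemma}\label{Le:Exchange}
Let $B\geq0$ be bounded and $\cL$-periodic, with $\|B\|_*:=\fint_{\cB}\tr\big((1-\Delta)^{1/2}B_k\big)dk<\infty$. Then, with $C=C(\cL,q)$,
\begin{equation}\label{Eq:Exchange}
\int_{\R^3}\frac{B_k\,dk}{1+|k|^2}\leq C\|B\|_*,\qquad
0\leq(X_B)_k=\frac1{2\pi^2}\int_{\R^3}\frac{B_{k'}\,dk'}{|k-k'|^2}\leq C(\|B\|+\|B\|_*).
\end{equation}
Furthermore, for any linear combination $B$ of such operators,
\begin{equation}\label{Eq:XFourier}
\cX(B)=\uTr(B^*X_B)=\frac1{2\pi^2}\fint_{\cB}\int_{\R^3}\frac{\tr(B_k^*B_{k'})}{|k-k'|^2}\,dk'\,dk.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Le:Exchange}]
For $k\in\cB$ write $B_k=\sum_n\theta_n|u_n\rangle\langle u_n|$, and let $v\in\fh$. The numbers $\langle u_n,e^{iG\cdot x}v\rangle$ are the Fourier coefficients of the scalar function $u_n^*v$. The embeddings $L^{6/5}\subset H^{-1}$ and $H^{1/2}\subset L^3$ give
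\[
\sum_{G\in\cL^*}\frac{\langle v,B_{k+G}v\rangle}{1+|G|^2}=\sum_n\theta_n\|u_n^*v\|_{H^{-1}}^2\leq C\|v\|^2\sum_n\theta_n\|u_n\|_{L^3}^2\leq C\|v\|^2\tr\big((1-\Delta)^{1/2}B_k\big).
\]
Integrating over $\cB$ yields the first bound. Next, $|x|^{-1}=\frac1{2\pi^2}\int|\xi|^{-2}e^{i\xi\cdot x}d\xi$, and $e^{i\xi\cdot x}Be^{-i\xi\cdot x}$ has fibres $B_{k-\xi}$. Inserting a factor $e^{-\delta|\xi|^2}$ and letting $\delta\to0$, we obtain the formula for $(X_B)_k$. To bound it we may take $k\in\cB$. We then use $\|B\|$ where $|k-k'|\leq1$ and the first bound elsewhere. Identity \eqref{Eq:XFourier} follows by linearity.
\end{proof}

By the Cauchy--Schwarz inequality, every element of $\cK_1$ satisfies
\begin{equation}\label{Eq:XBound}
\|\gamma\|_*+\|X_\gamma\|\leq C(1+T(\gamma))^{1/2},
\end{equation}
with $C$ independent of $\gamma$ and $\lambda$.

\begin{proof}[Proof of Proposition \ref{Pr:MeanField}]
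For $|p|\leq\frac12$ and $|y|\geq1$, each $p$-derivative of $|p-y|^{-2}$ is $O((1+|y|^2)^{-1})$. The smoothness in (1) thus follows from \eqref{Eq:Exchange}. The modulus of continuity follows from $0\leq\gamma_k\leq1$ and
\[
\int_{\{|y|<1\}}\big||p-y|^{-2}-|y|^{-2}\big|\,dy\lesssim\omega(|p|).
\]
On $\R^3/\cL$ we have $\|V\|_{L^2}\leq2Z\|\cG\|_{L^2}$, so $V$ is infinitesimally bounded with respect to $-\Delta$. Therefore $H_k=(-i\nabla+k)^2+\lambda V-\lambda(X_\gamma)_k$ is self-adjoint on $H^2$ with compact resolvent, and its eigenvectors obey the stated bounds. Finally,
\begin{equation}\label{Eq:Difference}
H_{k+p}-H_k=2p\cdot(-i\nabla+k)+|p|^2-\lambda\big((X_\gamma)_{k+p}-(X_\gamma)_k\big)
\end{equation}
is bounded in absolute value, as a form, by $C\omega(|p|)(H_k+C)$. The min-max principle gives \eqref{Eq:LogLip}.
\end{proof}

\section{Second-order optimality conditions}\label{Se:OC}

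\subsection{Main result}
We will argue by contradiction from the assumption
\begin{equation}\label{Eq:GS}\tag{$H$}
I_N=I_1\quad\text{for every }N\geq1.
\end{equation}

\begin{theorem}\label{Th:OC}
Let $\gamma$ be a metallic minimiser for $I_1$.
\begin{enumerate}
\item \underline{Quantitative bathtub inequality:} for each $j$ there are $\alpha,C,\delta_0>0$ such that every measurable $S\subset\R^3$ of diameter at most $\delta_0$ satisfies
\begin{equation}\label{Eq:Bathtub}
\alpha\,\cR(\one_S)\leq\int_S|\e_j-\mu|+C|S|^{7/5}.
\end{equation}
\item \underline{Bang-bang property:} $|\{\e_j=\mu\}|=0$ for each $j$, so that $\gamma=\one(H<\mu)$.
\item \underline{Stability inequality:} assume \eqref{Eq:GS}. For all $j,l\geq1$ and $\kappa\in\R^3$ there are $\alpha,\delta_0>0$ such that
\begin{equation}\label{Eq:Stability}
\alpha\,\cR(\phi)\leq\int\big(\e_j(k+\kappa)-\e_l(k)\big)\phi(k)^2\,dk
\end{equation}
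for every bounded measurable $\phi\geq0$ that has support of diameter at most $\delta_0$ and vanishes a.e. outside the open set $O_\kappa:=\{k:\,\e_l(k)<\mu<\e_j(k+\kappa)\}$.
\end{enumerate}
\end{theorem}

Two reductions are common to (1) and (3). By periodicity we may work in a fixed bounded set of momenta, and we take $\delta_0<\frac12\min_{G\in\cL^*\setminus\{0\}}|G|$. Moreover, $\cR^{1/2}$ is a norm, so
\begin{equation}\label{Eq:Split}
\cR(\phi_1+\dots+\phi_n)\leq n\big(\cR(\phi_1)+\dots+\cR(\phi_n)\big).
\end{equation}
We may therefore cut $S$, or the support of $\phi$, into a bounded number of disjoint pieces and treat each piece separately. By the compactness in Proposition \ref{Pr:MeanField}, we can arrange that on each piece the chosen eigenvectors of a given band are within distance $\frac14$ of one another in $\fh$.

\subsection{The quantitative bathtub inequality}
The number of electrons is constrained. We restore it by using the rest of the Fermi surface as a reservoir.

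\begin{lemma}\label{Le:Reservoir}
If $\min\e_l<\mu<\max\e_l$, then for small $\tau>0$ the sets $\{k\in\cB:\,0<\pm(\e_l(k)-\mu)<\tau\}$ both have measure at least $c\tau^{3/2}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Le:Reservoir}]
Choose a closed cylinder such that $\e_l<\mu$ on one end and $\e_l>\mu$ on the other. On each segment of this cylinder that is parallel to the axis and joins the two ends, $\e_l$ crosses both $(\mu-\tau;\mu)$ and $(\mu;\mu+\tau)$. By \eqref{Eq:LogLip}, $\e_l$ is $\frac23$-H\"older, so each crossing takes a length at least $c\tau^{3/2}$. We conclude by Fubini's theorem and periodicity.
\end{proof}

\begin{proof}[Proof of Points $(1)$ and $(2)$ of Theorem \ref{Th:OC}]
By \eqref{Eq:Aufbau}, $\gamma_k$ commutes with $H_k$. For $k\in S$ we can thus choose $a_k$ with $H_ka_k=\e_j(k)a_k$ and $\gamma_ka_k=\theta_ka_k$. After cutting $S$, we may assume that $\|a_k-a_{k'}\|\leq\frac14$ on $S$, and that either $\theta_k\leq\frac12$ on $S$ or $\theta_k>\frac12$ on $S$.

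Consider the first case. Let $l$ be a band as in Lemma \ref{Le:Reservoir}, with eigenvectors $b_k$, and set
\[
\tau:=|S|^{2/5},\qquad S':=\{k\in\cB:\,\mu-\tau<\e_l(k)<\mu\},\qquad\vartheta:=\frac{|S|}{2|S'|}\lesssim|S|^{2/5}.
\]
For small $\delta_0$ we have $\vartheta\leq1$. Define $\cL$-periodic operators by prescribing, modulo $\cL^*$, the fibres
\[
B_k:=\tfrac12\one_S(k)|a_k\rangle\langle a_k|,\qquad B'_k:=\vartheta\one_{S'}(k)|b_k\rangle\langle b_k|.
\]
Then $\gamma+B\leq1$, $\gamma-B'\geq0$ and $\uTr B=\uTr B'$. Hence $\gamma+Q\in\cK_1$ for $Q:=B-B'$. We have
\[
\uTr(HQ)=\uTr((H-\mu)Q)\lesssim\int_S|\e_j-\mu|+\tau|S|,\qquad\cD(Q)\lesssim\|\rho_Q\|_{L^\infty}^2\lesssim|S|^2.
\]
The integrand of \eqref{Eq:XFourier} for $B$ is non-negative, and $|\langle a_k,a_{k'}\rangle|\geq\frac34$ on $S\times S$. Also $\|X_{B'}\|\lesssim\vartheta$ by \eqref{Eq:Exchange}. It follows that
\[
\cX(Q)\geq\cX(B)-2\,\uTr(BX_{B'})\geq c\,\cR(\one_S)-C\vartheta|S|.
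\]
Since the left-hand side of \eqref{Eq:Expansion} is non-negative, we obtain \eqref{Eq:Bathtub}. In the second case we take $S':=\{k\in\cB:\,\mu<\e_l(k)<\mu+\tau\}$ and $Q:=B'-B$, and the estimates are the same.

For (2), suppose that $\{\e_j=\mu\}$ has a density point $k_0$, and let $S:=\{\e_j=\mu\}\cap\B(k_0;r)$. The left-hand side of \eqref{Eq:Bathtub} is at least $\alpha|S|^2/(4r^2)\gtrsim r^4$, while the right-hand side is $O(r^{21/5})$. This is impossible for small $r$.
\end{proof}

\subsection{Perturbations with a longer period}

\begin{proof}[Proof of Point $(3)$ of Theorem \ref{Th:OC}]
By monotone convergence we may assume that $\phi$ is supported in a compact set $\Sigma\subset O_\kappa$. We first treat the case where $\kappa\in N^{-1}\cL^*$ for some $N$.

\emph{Step 1: the competitor.} For $k\in\Sigma$, choose $a_k$ and $b_k$ with
\[
H_{k+\kappa}a_k=\e_j(k+\kappa)a_k,\qquad H_kb_k=\e_l(k)b_k.
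\]
After cutting, $\|a_k-a_{k'}\|$ and $\|b_k-b_{k'}\|$ are at most $\frac14$ on $\{\phi>0\}$. The maps
\[
J_-f:=(2\pi)^{-3/2}\int_\Sigma f(k)e^{ik\cdot x}b_k\,dk,\qquad J_+f:=(2\pi)^{-3/2}\int_\Sigma f(k)e^{i(k+\kappa)\cdot x}a_k\,dk
\]
are isometries from $L^2(\Sigma)$ into the spectral subspaces $\{H<\mu\}$ and $\{H>\mu\}$ respectively. Set $A:=J_+\phi J_-^*$. Then $A=e^{i\kappa\cdot x}B$, where $B$ is $\cL$-periodic with fibres $\phi(k)|a_k\rangle\langle b_k|$. In particular, $A$ is $N\cL$-periodic and
\begin{equation}\label{Eq:RhoA}
\rho_A=(2\pi)^{-3}e^{i\kappa\cdot x}\int\phi(k)\,b_k^*a_k\,dk.
\end{equation}
This function has mean zero. That is clear if $\kappa\notin\cL^*$. If $\kappa\in\cL^*$, then $e^{i\kappa\cdot x}a_k$ and $b_k$ are eigenvectors of $H_k$ with distinct eigenvalues, hence orthogonal. Thus $\uTr A=0$, and likewise $\uTr(HA)=0$.

For small $\tau$ define
\[
\gamma^\tau:=\gamma+\tau(A+A^*)+2\tau^2(AA^*-A^*A).
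\]
On $\operatorname{ran}J_-\oplus\operatorname{ran}J_+\simeq L^2(\Sigma;\C^2)$, this operator is the multiplication by
\[
\begin{pmatrix}1-2\tau^2\phi^2&\tau\phi\\ \tau\phi&2\tau^2\phi^2\end{pmatrix},
\]
which has trace $1$ and determinant $\tau^2\phi^2(1-4\tau^2\phi^2)\geq0$. On the orthogonal complement it equals $\gamma$. Since $\uTr AA^*=\uTr A^*A$, we have $\gamma^\tau\in\cK_N$.

\emph{Step 2: the second variation.} By \eqref{Eq:GS}, $\cE(\gamma^\tau)\geq\cE(\gamma)$. In \eqref{Eq:Expansion} the term of order $\tau$ vanishes, and the term of order $\tau^2$ gives
\[
\frac\lambda2(\cX-\cD)(A+A^*)\leq\frac2{(2\pi)^3}\int\big(\e_j(k+\kappa)-\e_l(k)\big)\phi^2.
\]
The same holds with $iA$ in place of $A$. The forms $\cX$ and $\cD$ are Hermitian and invariant under taking adjoints. Averaging the two inequalities therefore yields
\begin{equation}\label{Eq:SecondVariation}
\lambda\big(\cX(A)-\cD(A)\big)\leq\frac2{(2\pi)^3}\int\big(\e_j(k+\kappa)-\e_l(k)\big)\phi^2.
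\end{equation}

\emph{Step 3: absorbing the lower-order terms.} By \eqref{Eq:XFourier},
\[
\cX(A)=\cX(B)=\frac1{16\pi^5}\sum_{G\in\cL^*}\iint\frac{\langle a_k,e^{-iG\cdot x}a_{k'}\rangle\langle b_{k'},e^{iG\cdot x}b_k\rangle}{|k-k'-G|^2}\,\phi(k)\phi(k')\,dk\,dk'.
\]
For $G=0$, the numerator has real part at least $\frac12$. For $G\neq0$, the denominators are bounded below. The numerators are absolutely summable with a uniform bound, by Parseval's identity and the $L^\infty$ bounds on $a_k$ and $b_k$. Together with \eqref{Eq:RhoA}, this gives
\[
\cX(A)\geq c\,\cR(\phi)-C\Big(\int\phi\Big)^2,\qquad\cD(A)\leq Cd_\kappa^{-2}\Big(\int\phi\Big)^2,
\]
where $d_\kappa$ is the smallest non-zero value of $|G+\kappa|$ for $G\in\cL^*$. Since $(\int\phi)^2\leq\delta_0^2\,\cR(\phi)$, \eqref{Eq:Stability} follows from \eqref{Eq:SecondVariation} when $\delta_0$ is small.

\emph{Step 4: general $\kappa$.} In the remaining case $\kappa\notin\cL^*$, and $\kappa$ is the limit of vectors $\kappa_n\in\bigcup_NN^{-1}\cL^*$. The numbers $d_{\kappa_n}$ are bounded below, so the constants above are uniform in $n$. For large $n$ we have $\Sigma\subset O_{\kappa_n}$, and we pass to the limit in \eqref{Eq:Stability}.
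\end{proof}

We will test \eqref{Eq:Bathtub} and \eqref{Eq:Stability} on thin discs. Let $\phi(p)=\one_{\{|p'|\leq r/2\}}\psi(t)$, where $\psi\geq0$ is supported in an interval of length $h\leq r/8$. Then, with a universal constant,
\begin{equation}\label{Eq:Disc}
\cR(\phi)\geq c\,r^2\log(r/h)\Big(\int\psi\Big)^2.
\end{equation}
Indeed, for $|p'|\leq r/4$, the integral of $(|p'-y'|^2+h^2)^{-1}$ over $\{|y'|\leq r/2\}$ is at least $\pi\log(1+r^2/(16h^2))$.

\part{Non-degeneracy and flatness at exposed points}\label{Pa:BU}

\section*{Plan of the part}
In Section \ref{Se:Reduction} we reduce the problem near an exposed point to a matrix-valued integral equation. We prove non-degeneracy in Section \ref{Se:ND} and flatness in Section \ref{Se:Flat}. Assumption \eqref{Eq:GS} is not used in this part.

\section{The free boundary equation at an exposed point}\label{Se:Reduction}

\subsection{Main result}

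\begin{definition}\label{De:Exposed}
A point $k_0$ is \emph{exposed for the band $j$ in the direction} $e\in\mathbb S^2$ if
\[
\e_{j-1}(k_0)<\mu=\e_j(k_0)\qquad\text{and}\qquad\e_j>\mu\ \text{ in }\B(k_0+r_*e;r_*)\ \text{ for some }r_*>0.
\]
\end{definition}

The eigenvalue $\mu$ of $H_{k_0}$ may be multiple, for instance because of spin.

\begin{theorem}\label{Th:Flat}
Let $\gamma$ be a metallic minimiser for $I_1$, and let $k_0$ be exposed for the band $j$ in the direction $e$. There exists $\beta>0$ such that, for all small $r$ and all $|p|\leq r$,
\[
\e_j(k_0+p)>\mu\ \text{ if }\ p\cdot e>r^{1+\beta},\qquad\e_j(k_0+p)<\mu\ \text{ if }\ p\cdot e<-r^{1+\beta}.
\]
\end{theorem}

We keep these assumptions for the rest of this part.

\subsection{Reduction to finitely many bands}
Let $P$ be the orthogonal projection onto $\ker(H_{k_0}-\mu)$. This eigenspace corresponds to the bands $j,\dots,j'$ for some $j'\geq j$. On $\operatorname{ran}P$ we consider the Hermitian matrices
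\[
u(p):=\frac{2\pi^2}\lambda P(H_{k_0+p}-\mu)P,\qquad s(y):=\one_{\{|y|<1\}}P\gamma_{k_0+y}P.
\]
They satisfy $u(0)=0$ and $0\leq s\leq1$.

\begin{lemma}\label{Le:Matrix}
For small $|p|$:
\begin{enumerate}
\item the ordered eigenvalues of $u(p)$ are $\frac{2\pi^2}\lambda(\e_i(k_0+p)-\mu)+O(|p|^{3/2})$, $j\leq i\leq j'$;
\item $\|s(p)\|\lesssim|p|^{3/2}$ if $p\cdot e>|p|^2/(2r_*)$, and $\|1-s(p)\|\lesssim|p|^{3/2}$ if $\e_{j'}(k_0+p)<\mu$;
\item $u(p)\geq-C|p|^{3/2}$ if $p\cdot e=0$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Le:Matrix}]
Write $h:=H_{k_0+p}-\mu$, and let $P_p$ be its spectral projection for the bands $j,\dots,j'$. The other eigenvalues of $h$ stay away from $0$. For a unit vector $v\in\operatorname{ran}P$, \eqref{Eq:Difference} gives $\|hv\|\lesssim|p|^{3/4}$, and hence $\|(1-P_p)v\|\lesssim|p|^{3/4}$. Thus $P_p$ is a bijection from $\operatorname{ran}P$ onto $\operatorname{ran}P_p$, with
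\[
\|P_pv\|^2=1+O(|p|^{3/2}),\qquad\langle v,hv\rangle=\langle P_pv,hP_pv\rangle+O(|p|^{3/2}).
\]
The min-max principle yields (1).

The first condition in (2) means that $k_0+p$ lies in the touching ball. Then $\gamma_{k_0+p}P_p=0$, so $\langle v,s(p)v\rangle\leq\|(1-P_p)v\|^2$. Under the second condition $(1-\gamma_{k_0+p})P_p=0$, and we argue in the same way.

If $p\cdot e=0$, then $k_0+p$ is at distance $O(|p|^2)$ from the touching ball. By \eqref{Eq:LogLip}, $\e_j(k_0+p)\geq\mu-C|p|^{3/2}$, and (3) follows from (1).
\end{proof}

\subsection{The slope at scale $r$}
By Proposition \ref{Pr:MeanField} there is a triple $L$ of Hermitian matrices such that
\[
u(p)=L\cdot p-\int\Big(\frac1{|p-y|^2}-\frac1{|y|^2}\Big)s(y)\,dy+O(|p|^2).
\]
For small $r>0$ we introduce
\[
g(r):=L-2\int_{\{|y|>r\}}\frac y{|y|^4}s(y)\,dy,\qquad K_r(p,y):=\frac1{|p-y|^2}-\frac1{|y|^2}-\one_{\{|y|>r\}}\frac{2p\cdot y}{|y|^4}.
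\]
The free boundary equation then reads
\begin{equation}\label{Eq:FB}
u(p)=g(r)\cdot p-\int K_r(p,y)s(y)\,dy+O(|p|^2),
\end{equation}
where the error does not depend on $r$.

The function $(y\cdot e)|y|^{-4}s(y)$ is integrable on $\{y\cdot e>0\}$. Indeed, it is $O(|y|^{-3/2})$ where $y\cdot e>|y|^2/(2r_*)$, by Lemma \ref{Le:Matrix}, and $O(|y|^{-2})$ on the rest of this half-space. Consequently
\begin{equation}\label{Eq:M}
g(r)\cdot e=M(r)+O(1),\qquad M(r):=2\int_{\{|y|>r,\ y\cdot e<0\}}\frac{|y\cdot e|}{|y|^4}s(y)\,dy.
\end{equation}
The matrix $M(r)$ is non-negative, and it is non-decreasing as $r$ decreases.

\begin{lemma}\label{Le:Kernel}
Let $p=p'+te$ with $|p|\leq r$, and let $0<w\leq\frac14$. With universal constants,
\begin{gather}
|K_r(p,y)|\leq C\big(|p-y|^{-2}+|y|^{-2}\big)\one_{\{|y|\leq2r\}}+Cr^2|y|^{-4}\one_{\{|y|>2r\}},\label{Eq:K1}\\
\int_{\{y\cdot e<0\}}K_r(p,y)\,dy=-2\pi t\Big(\log\frac r{|t|}+\frac12\Big),\label{Eq:K2}\\
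\int_{W(r,w)}|K_r(p,y)|\,dy\leq Crw\log\frac1w,\label{Eq:K3}
\end{gather}
where $W(r,w):=\big\{y:\,|y\cdot e|\leq4wr\max(1,|y|/r)^{5/4}\big\}$, and the right-hand side of \eqref{Eq:K2} is $0$ for $t=0$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Le:Kernel}]
Estimate \eqref{Eq:K1} follows from Taylor's formula. For $z>0$, the integral of $K_r(p,\cdot)$ over the plane $\{y\cdot e=-z\}$ equals
\[
2\pi\log\frac z{|z+t|}+\frac{2\pi tz}{\max(r,z)^2}.
\]
Integrating in $z$ gives \eqref{Eq:K2}.

For \eqref{Eq:K3}, the integral of $|p-y|^{-2}$ over $\{|y|\leq2r,\ y\cdot e=z\}$ is at most $\pi\log(1+9r^2/(z-t)^2)$. Integrating this over $|z|\leq10wr$ gives at most $Crw\log(1/w)$. The term $|y|^{-2}$ is the case $p=0$. Finally, $W(r,w)$ fills a fraction at most $Cw2^{n/4}$ of the shell $\{2^nr<|y|\leq2^{n+1}r\}$. This shell contributes at most $Crw2^{-3n/4}$, which is summable over $n\geq1$.
\end{proof}

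\section{Non-degeneracy}\label{Se:ND}
As in \cite{FMP}, we exclude a degenerate blow-up by inserting an explicit set in the quantitative bathtub inequality.

\begin{proposition}\label{Pr:ND}
The smallest eigenvalue of $M(r)$ tends to $+\infty$ as $r\to0^+$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{Pr:ND}]
Suppose that it stays below some $C_1$. The sets of unit vectors $v$ with $\langle v,M(r)v\rangle\leq C_1$ are compact, non-empty and nested, so some $v$ lies in all of them. Set $s_v:=\langle v,sv\rangle$ and $g_v(r):=\langle v,g(r)v\rangle\in\R^3$. Then
\[
\int_{\{y\cdot e<0\}}\frac{|y\cdot e|}{|y|^4}s_v(y)\,dy<\infty,\qquad|g_v(r)\cdot e|\leq C.
\]
The measure $|y\cdot e||y|^{-4}dy$ is scale invariant. Hence $s_v(r\,\cdot)\to0$ locally in measure on $\{y\cdot e<0\}$ as $r\to0$. The same is true on $\{y\cdot e>0\}$ by Lemma \ref{Le:Matrix}(2). By \eqref{Eq:K1}, the functions $K_1(p,\cdot)$, $|p|\leq1$, are uniformly integrable and have uniformly small tails. Rescaling, we get
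\[
\sup_{|p|\leq r}\Big|\int K_r(p,y)s_v(y)\,dy\Big|=o(r).
\]
By \eqref{Eq:FB}, $\langle v,u(p)v\rangle=g_v(r)\cdot p+o(r)$ uniformly for $|p|\leq r$. Lemma \ref{Le:Matrix}(3), applied at $p'$ and at $-p'$, shows that $g_v(r)\cdot p'=o(r)$. Lemma \ref{Le:Matrix}(1) now gives
\begin{equation}\label{Eq:Degenerate}
\e_j(k_0+p)-\mu\leq C|t|+o(r)\qquad\text{for }|p|\leq r.
\end{equation}

Fix $\delta\in(0;\frac18)$ and let $S:=k_0+\{|p'|\leq r/2,\ \delta r\leq t\leq2\delta r\}$. For small $r$ this set lies in the touching ball, where $\e_j>\mu$. Combining \eqref{Eq:Bathtub}, \eqref{Eq:Disc} and \eqref{Eq:Degenerate}, we find
\[
c\,\delta^2r^4\log(1/\delta)\leq C\delta^2r^4+o(r^4)+Cr^{21/5},
\]
with $c$ and $C$ independent of $\delta$. We divide by $\delta^2r^4$ and let $r\to0$. This gives $c\log(1/\delta)\leq C$, which is false for small $\delta$.
\end{proof}

\section{Improvement of flatness}\label{Se:Flat}

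\begin{proof}[Proof of Theorem \ref{Th:Flat}]
Let $b\in(0;\frac14]$ and a small $r_0\leq r_*/2$ be chosen below. Set
\[
r_i:=2^{-i}r_0,\qquad w_i:=\tfrac14\,2^{-bi},
\]
and let $m_0$ be the smallest eigenvalue of $M(r_0)$. Until the last paragraph, the constants in this proof do not depend on $b$, $r_0$ or $i$. We show by induction on $i\geq0$ that
\begin{equation}\label{Eq:Induction}\tag{$P_i$}
\e_{j'}(k_0+p)<\mu\qquad\text{whenever }|p|\leq r_i\text{ and }p\cdot e<-w_ir_i.
\end{equation}
Assume $(P_n)$ for all $n<i$. For $i=0$ nothing is assumed.

\emph{Step 1: growth of the slope.} Let $n<i$. By $(P_n)$ and Lemma \ref{Le:Matrix}(2), we have $s\geq\frac12$ on $\{r_{n+1}<|y|\leq r_n,\ y\cdot e<-r_n/4\}$. Hence $M(r_{n+1})\geq M(r_n)+c$, and \eqref{Eq:M} gives
\begin{equation}\label{Eq:Growth}
g(r_i)\cdot e\geq m_0+ci-C.
\end{equation}

\emph{Step 2: comparison with a half-space.} We claim that
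\begin{equation}\label{Eq:HalfSpace}
\big\|s(y)-\one_{\{y\cdot e<0\}}\big\|\lesssim|y|^{3/2}\qquad\text{if }|y|\leq r_0\text{ and }y\notin W(r_i,w_i).
\end{equation}
For $i=0$ there is no such $y$. Otherwise, let $n<i$ be the largest index with $|y|\leq r_n$. Then $r_n\leq2\max(r_i,|y|)$ and $w_n\leq w_i(r_n/r_i)^{1/4}$, so that
\[
|y\cdot e|>w_nr_n\geq\frac{|y|^2}{2r_*}.
\]
Thus \eqref{Eq:HalfSpace} follows from Lemma \ref{Le:Matrix}(2), together with $(P_n)$ when $y\cdot e<0$.

Let $|p|\leq r_i$ and $\eta_i:=r_iw_i\log(1/w_i)$. We use \eqref{Eq:K3} on $W(r_i,w_i)$, \eqref{Eq:K1} and \eqref{Eq:HalfSpace} on the rest of $\{|y|\leq r_0\}$, and \eqref{Eq:K1} on $\{|y|>r_0\}$. This gives
\[
\int|K_{r_i}(p,y)|\,\big\|s(y)-\one_{\{y\cdot e<0\}}\big\|\,dy\lesssim\eta_i+r_i^2+\frac{r_i^2}{r_0}\lesssim\eta_i.
\]
We also have $r_i^{3/2}\lesssim\eta_i$. By \eqref{Eq:FB} and \eqref{Eq:K2},
\begin{equation}\label{Eq:Profile}
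u(p)=g(r_i)\cdot p'+t\Big(g(r_i)\cdot e+2\pi\log\frac{r_i}{|t|}+\pi\Big)+O(\eta_i).
\end{equation}

\emph{Step 3: conclusion.} Take $t=0$ in \eqref{Eq:Profile} and apply Lemma \ref{Le:Matrix}(3) at $p'$ and at $-p'$. This shows that $\|g(r_i)\cdot p'\|\lesssim\eta_i$. Now let $t<-w_ir_i$, and suppose that $m_0$ exceeds the constant $C$ in \eqref{Eq:Growth}. Lemma \ref{Le:Matrix}(1), \eqref{Eq:Growth} and \eqref{Eq:Profile} yield
\[
\frac{2\pi^2}\lambda\big(\e_{j'}(k_0+p)-\mu\big)\leq-w_ir_i\big(m_0+ci-C_2(1+bi)\big)
\]
for some constant $C_2\geq C$. We choose $b$ so that $C_2b\leq c$. By Proposition \ref{Pr:ND}, we can choose $r_0$ so small that $m_0>C_2$. The right-hand side is then negative, which proves \eqref{Eq:Induction}.

Since $\e_j\leq\e_{j'}$ and $w_ir_i=\frac14r_0^{-b}r_i^{1+b}$, the second assertion of the theorem holds with $\beta:=b/2$ for small $r$. The first follows from the touching ball.
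\end{proof}

\part{Instability of the Fermi surface}\label{Pa:Instability}

\section*{Plan of the part}
Section \ref{Se:Overhauser} shows that two exposed points with opposite directions contradict \eqref{Eq:GS}. We construct such points for dense crystals in Section \ref{Se:Dense}, and for metals with even bands in Section \ref{Se:Even}. By Proposition \ref{Pr:Background}(2), the failure of \eqref{Eq:GS} implies \eqref{Eq:Strict}.

\section{Exposed points with opposite directions}\label{Se:Overhauser}

\begin{proposition}\label{Pr:Overhauser}
Let $\gamma$ be a metallic minimiser for $I_1$. Suppose that $k_+$ is exposed for a band $j$ in a direction $e$, and that $k_-$ is exposed for a band $l$ in the direction $-e$. Then $I_N<I_1$ for some $N$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{Pr:Overhauser}]
Assume \eqref{Eq:GS}. Let $\beta$ be an exponent for which Theorem \ref{Th:Flat} holds at both points. For small $r$, consider
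\[
\Sigma_r:=\big\{p=p'+te:\ |p'|\leq r/2,\ \ 2r^{1+\beta}\leq t\leq r^{1+\beta/2}\big\}.
\]
For $p\in\Sigma_r$ we have $\e_l(k_-+p)<\mu<\e_j(k_++p)$, and both inequalities are reversed at $p'-te$. Each of the two bands thus takes the value $\mu$ somewhere on the segment from $p$ to $p'-te$. By \eqref{Eq:LogLip},
\[
\e_j(k_++p)-\e_l(k_-+p)\lesssim t\,|\log r|\qquad\text{on }\Sigma_r.
\]
We apply \eqref{Eq:Stability} with $\kappa:=k_+-k_-$ and $\phi(k_-+p):=t^{-1}\one_{\Sigma_r}(p)$. The integral of $dt/t$ over the range of $t$ is comparable to $|\log r|$. Hence the right-hand side of \eqref{Eq:Stability} is $O(r^2|\log r|^2)$. On the other hand, \eqref{Eq:Disc} with $h=r^{1+\beta/2}$ gives $\cR(\phi)\gtrsim r^2|\log r|^3$. This is a contradiction for small $r$.
\end{proof}

\section{The case of dense crystals}\label{Se:Dense}

\begin{proof}[Proof of Theorem \ref{Th:Dense}]
For each $\lambda\leq1$, take a minimiser for $I_1$. In this proof the constants do not depend on $\lambda$. By Proposition \ref{Pr:Background}(1) and \eqref{Eq:XBound}, $\|X_\gamma\|\leq C$. Since also $\|V\|_{L^2}\leq C$, we have
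\[
\pm\big(V-(X_\gamma)_k\big)\leq C\big(1+(-i\nabla+k)^2\big)\qquad\text{for }k\in\cB.
\]
Let $\e_1^0(k)\leq\e_2^0(k)\leq\dots$ be the numbers $|k+G|^2$, $G\in\cL^*$, each repeated $q$ times, and let $\e^0_0:=-\infty$. By the min-max principle,
\begin{equation}\label{Eq:Free}
|\e_j(k)-\e_j^0(k)|\leq C\lambda\big(1+\e_j^0(k)\big)\qquad\text{for all }j\geq1\text{ and all }k.
\end{equation}
The counting function $\fint_\cB\#\{j:\,\e^0_j(k)\leq a\}\,dk=qa_+^{3/2}/(6\pi^2)$ is continuous, and increasing for $a>0$. From \eqref{Eq:Aufbau}, \eqref{Eq:Free} and $\uTr\gamma=Z$ we infer that $\mu\to k_F^2$ as $\lambda\to0$, where $k_F:=(6\pi^2Z/q)^{1/3}$.

Choose $e\in\mathbb S^2$ such that $|k_Fe+G|\neq k_F$ for all $G\in\cL^*\setminus\{0\}$. This excludes only finitely many circles, and $-e$ has the same property. Set
\[
j:=1+q\,\#\{G\in\cL^*:\,|k_Fe+G|<k_F\}.
\]
On a small closed ball $F$ centred at $k_Fe$, we have $\e_j^0(k)=|k|^2$ and $\e_{j-1}^0(k)\leq k_F^2-c$. For small $\lambda$, it follows that $\e_j-\mu$ takes both signs on $F$, so that $\gamma$ is metallic, and that $\e_{j-1}<\mu$ on $F$.

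Let $k_+$ maximise $k\cdot e$ over the compact set $\{k\in F:\,\e_j(k)\leq\mu\}$. As $\lambda\to0$, this set is contained in $\{|k|\leq k_F+o(1)\}$ and contains a point $(k_F-o(1))e$. Hence $k_+\to k_Fe$, and $k_+$ is interior to $F$ for small $\lambda$. By maximality, $\e_j>\mu$ on $\{k\in F:\,(k-k_+)\cdot e>0\}$, and by continuity $\e_j(k_+)=\mu$. So $k_+$ is exposed in the direction $e$.

The same construction near $-k_Fe$ gives a point that is exposed in the direction $-e$. Proposition \ref{Pr:Overhauser} concludes the proof.
\end{proof}

\section{The case of metals with even bands}\label{Se:Even}

\subsection{Main result}
For general $\lambda$ we have no explicit information on the bands. We use the stability inequality a second time.

\begin{proposition}\label{Pr:Exposed}
Under \eqref{Eq:GS}, every metallic minimiser for $I_1$ has an exposed point.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{Th:Metal}]
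Assume \eqref{Eq:GS}. By Proposition \ref{Pr:Exposed}, some $k_0$ is exposed in a direction $e$. The bands are even, so $-k_0$ is exposed in the direction $-e$. Proposition \ref{Pr:Overhauser} then contradicts \eqref{Eq:GS}.
\end{proof}

\subsection{Bands cannot touch along the whole Fermi surface}

\begin{proof}[Proof of Proposition \ref{Pr:Exposed}]
Let $j$ be the smallest index with $\max\e_j>\mu$. Then $\e_{j-1}\leq\mu$ everywhere, and $\min\e_j<\mu$ because $\gamma$ is metallic. Let $U:=\{\e_j>\mu\}$ and $d:=\operatorname{dist}(\cdot,\R^3\setminus U)$.

Suppose first that $\e_{j-1}(k_1)<\mu$ at some $k_1\in\partial U$. For $k_2\in U$ close to $k_1$, the ball $\B(k_2;d(k_2))\subset U$ touches $\partial U$ at a point $k_0$ close to $k_1$. Then $\e_{j-1}(k_0)<\mu$, so $k_0$ is exposed.

It remains to exclude the case where $j\geq2$ and $\e_{j-1}=\mu$ on $\partial U$. In that case \eqref{Eq:LogLip} gives $\e_j-\e_{j-1}\lesssim\omega(d)$ where $0<d\leq\frac14$. Moreover, $\e_{j-1}<\mu$ a.e. by Theorem \ref{Th:OC}(2). Let $\delta_0\leq\frac14$ be given by Theorem \ref{Th:OC}(3) for $\kappa=0$ and $l=j-1$. Both $U$ and its complement have interior points. Sliding a small ball from one to the other, we find a ball $\B_0$ of diameter at most $\delta_0$ with $|\B_0\cap U|=\frac12|\B_0|$. Then
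\begin{equation}\label{Eq:Hardy}
\cR(\phi)\leq C\int\omega(d)\,\phi^2\qquad\text{for all bounded $\phi\geq0$ vanishing outside }U\cap\B_0.
\end{equation}
Consider the disjoint layers
\[
U_i:=\{k\in\B_0:\,2^{-i-1}<d(k)\leq2^{-i}\},\qquad\sigma_i:=2^{i+1}|U_i|,
\]
and note that $\omega(d)\lesssim i2^{-i}$ on $U_i$.

\emph{Step 1: many layers are thin.} Let $\bar\sigma>0$, and suppose that the set $\mathcal I$ of indices $i\in(n;2n]$ with $\sigma_i>\bar\sigma$ has at least $n/2$ elements. For $\phi:=\sum_{i\in\mathcal I}\one_{U_i}/|U_i|$, \eqref{Eq:Hardy} gives
\[
\frac{n^2}4\leq\Big(\int\phi\Big)^2\leq\cR(\phi)\leq C\sum_{i\in\mathcal I}\frac i{\sigma_i}\leq\frac{2Cn^2}{\bar\sigma}.
\]
We fix $\bar\sigma$ so large that this is impossible. For every $n\geq 2$, the set $\mathcal I_n:=\{i\in(n;2n]:\,\sigma_i\leq\bar\sigma\}$ then has at least $n/2$ elements.

\emph{Step 2: a measure of finite energy on the reduced boundary.} Define
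\[
\phi_n:=\frac1{\#\mathcal I_n}\sum_{i\in\mathcal I_n}2^{i+1}\one_{U_i}.
\]
We have $\int\phi_n\leq\bar\sigma$, and \eqref{Eq:Hardy} gives $\cR(\phi_n)\lesssim n^{-2}\sum_{i\in\mathcal I_n}i\sigma_i\lesssim\bar\sigma$. A subsequence of $\phi_n\,dk$ converges weakly to a measure $\nu$, and $\cR(\nu)<\infty$ by lower semicontinuity.

We use standard facts on sets of finite perimeter \cite{Maggi}. By the coarea formula, $\phi_n\,dk$ is an average of the perimeter measures in $\B_0$ of the sets $\{d>\tau\}$, over levels $0<\tau\leq2^{-n}$. These sets converge to $U$ in $L^1(\B_0)$ as $\tau\to0$. By lower semicontinuity of the perimeter, also against continuous non-negative weights, $U$ has finite perimeter in $\B_0$ and
\[
\nu\geq\mathcal H^2\llcorner(\partial^*U\cap\B_0),
\]
where $\partial^*U$ is the reduced boundary. This measure is non-zero by the relative isoperimetric inequality. At each $k\in\partial^*U\cap\B_0$, De Giorgi's theorem gives $\nu(\B(k;r))\geq r^2$ for small $r$, whence
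\[
\int\frac{d\nu(k')}{|k-k'|^2}=2\int_0^\infty\frac{\nu(\B(k;r))}{r^3}\,dr=+\infty.
\]
Thus $\cR(\nu)=+\infty$, a contradiction.
\end{proof}

\appendix
\part*{Appendix}

\section{Proof of Proposition \ref{Pr:Background}}\label{Ap:Background}

\subsection{Existence of minimisers}

\begin{proof}[Proof of Point $(1)$]
For $\gamma\in\cK_1$, the Sobolev inequality in each fibre gives $\|\rho_\gamma\|_{L^3}\leq C(1+T(\gamma))$. By interpolation, $\|\rho_\gamma\|_{L^2}\leq C(1+T(\gamma))^{3/4}$. Since $\cG\in L^2$, \eqref{Eq:XBound} yields
\[
\cE(\gamma)\geq T(\gamma)-C\lambda(1+T(\gamma))^{3/4},
\]
with $C$ independent of $\lambda$. Comparing with a fixed element of $\cK_1$, we see that $T$ is bounded along minimising sequences, and that it is bounded on minimisers uniformly in $\lambda\leq1$.

Take a minimising sequence. After extraction, the matrix entries of its fibres in the plane-wave basis converge weakly-$*$ in $L^\infty(\cB)$. The bounds $0\leq\gamma\leq1$ pass to the limit and $T$ is lower semicontinuous. It remains to see that $\uTr\gamma$ and the Coulomb terms converge.

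Let $\Pi$ be the projection onto the plane waves with $|G|\leq K$, and set $\tilde\gamma_k:=\Pi\gamma_k\Pi$ for $k\in\cB$. If $T(\gamma)\leq C$, the Cauchy--Schwarz inequality gives $\fint_\cB\tr|\gamma_k-\tilde\gamma_k|\,dk\leq C/K$. By interpolation, $\|\rho_\gamma-\rho_{\tilde\gamma}\|_{L^2}\leq CK^{-1/4}$. By Lemma \ref{Le:Exchange}, $|\cX(\gamma)-\cX(\tilde\gamma)|\leq C/K$. For fixed $K$, $\rho_{\tilde\gamma}$ is a trigonometric polynomial whose coefficients are weakly continuous. Also, $\cX(\tilde\gamma)$ is a finite sum of forms with kernels $|k-k'-G|^{-2}$, and these are compact on $L^2(\cB)$. The required convergence follows by letting $K\to\infty$.
\end{proof}

\subsection{The upper bound in the thermodynamic limit}

\begin{proof}[Proof of Point $(2)$]
Let $\gamma\in\cK_N$ and $\rho:=\rho_\gamma\in L^3_{\mathrm{loc}}$.

\emph{Step 1: localisation.} Choose a real Schwartz function $\zeta$ with $\int\zeta^2=1$, even about the point $\bar y:=Z^{-1}\sum_iz_iy_i$, and with Fourier transform supported in $\B(0;\delta)$. We take $\delta$ so small that $\B(0;3\delta)$ contains no non-zero point of $N^{-1}\cL^*$. Write $\zeta_R:=\zeta(\cdot-R)$. Poisson summation gives $\sum_{R\in\cL}\zeta_R^2=1$ and, for every $N\cL$-periodic $h\in L^1_{\mathrm{loc}}$,
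\begin{equation}\label{Eq:Moments}
\int\zeta_R^2h=\fint h,\qquad\int x\,\zeta_R^2h=(\bar y+R)\fint h,\qquad\int|\nabla\zeta_R|^2h=\|\nabla\zeta\|_{L^2}^2\fint h.
\end{equation}
Set $\chi:=(\sum_{R\in\Lambda}\zeta_R^2)^{1/2}$ and $\Gamma:=\chi\gamma\chi$. Then $0\leq\Gamma\leq1$ and $\Tr\Gamma=Z\,\#\Lambda$. We have $|\nabla\chi|^2\leq\sum_{R\in\Lambda}|\nabla\zeta_R|^2$ and $\|\nabla\zeta\|_{L^2}\leq\delta$. The triangle inequality for the Hilbert--Schmidt norm of $\nabla\chi\gamma^{1/2}$ and \eqref{Eq:Moments} therefore give
\begin{equation}\label{Eq:Kinetic}
\Tr(-\Delta\Gamma)\leq\#\Lambda\,\big(T(\gamma)^{1/2}+\delta Z^{1/2}\big)^2.
\end{equation}

\emph{Step 2: the exchange energy.} Suppose that $c(R,R')$ is invariant under simultaneous translations by $N\cL$ and absolutely summable in $R'$. Let $\mathcal P$ be a set of representatives of $\cL/N\cL$. The van Hove property and dominated convergence imply
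\begin{equation}\label{Eq:Average}
\frac1{\#\Lambda_n}\sum_{R,R'\in\Lambda_n}c(R,R')\longrightarrow\frac1{N^3}\sum_{R\in\mathcal P}\sum_{R'\in\cL}c(R,R').
\end{equation}
We apply this to $c(R,R')=\iint\zeta_R^2(x)\zeta_{R'}^2(y)|\gamma(x,y)|^2/|x-y|$. By \eqref{Eq:Moments}, $\sum_{R'}c(R,R')=\cX(\gamma)$. Hence the exchange integral of $\Gamma$, divided by $\#\Lambda_n$, converges to $\cX(\gamma)$.

\emph{Step 3: the electrostatic energy.} We have $\rho_\Gamma-\fn_\Lambda=\sum_{R\in\Lambda}f_R$, where $f_R:=\zeta_R^2\rho-\fn(\cdot-R)$. Each $f_R$ decays rapidly away from $R$, and it has no charge and no dipole moment by \eqref{Eq:Moments}. A multipole expansion gives $D(f_R,f_{R'})=O(|R-R'|^{-5})$, so \eqref{Eq:Average} applies. The limit is $N^{-3}\sum_{R\in N\cL}\Phi(R)$, where
\[
\Phi(x):=D\big(f,f(\cdot-x)\big),\qquad f:=\sum_{R\in\mathcal P}f_R.
\]
The function $\Phi$ is integrable, and its Fourier transform $4\pi|\widehat f(\xi)|^2/|\xi|^2$ vanishes at the origin. The $N\cL$-periodisation of $f$ is $\rho-\fn_\cL$, where $\fn_\cL:=\sum_{R\in\cL}\fn(\cdot-R)$. Hence, as distributions,
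\[
\frac1{N^3}\sum_{R\in N\cL}\Phi(x+R)=4\pi\sum_{G\in N^{-1}\cL^*\setminus\{0\}}\frac{|\widehat\rho(G)-\widehat{\fn_\cL}(G)|^2}{|G|^2}\,e^{iG\cdot x}.
\]
We subtract $\sum_iz_i^2/|x|$ from both sides and let $x\to0$. On the left this removes exactly the self-energies of the nuclei, and leaves $N^{-3}\sum_{R\in N\cL}\Phi(R)$. On the right we obtain $\cD(\gamma)-2\fint(\cG*\fn)\rho+2c_M$.

Combining this with Step 2 and \eqref{Eq:Kinetic}, and then letting $\delta\to0$, we get $\limsup_nE(\Lambda_n)/\#\Lambda_n\leq\cE(\gamma)$. Taking the infimum over $\gamma\in\cK_N$ completes the proof.
\end{proof}

\end{document}
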